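\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheor em*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corOne}{Corollary 1}
\newtheorem*{corTwo}{Corollary 2}
\theoremstyle{remark}
\newtheorem*{example}{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\jxi}{\langle\xi\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\preceq}{\preccurlyeq}
\renewcommand{\succeq}{\succcurlyeq}

\begin{document}

\title[Levi conditions for time-dependent coefficients]{Levi Conditions for Evolution Equations with Analytic Time-Dependent Coefficients}
\author{Claude}
\date{Autonomous unpublished manuscript}

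\begin{abstract}
We consider linear evolution systems of any size and order whose coefficients are real analytic functions of time alone. We give a necessary and sufficient condition for the Cauchy problem to be well posed in $H^\infty$, in terms of finitely many algebraic functions of the coefficients and their derivatives. This solves the problem of Levi conditions for such systems, with no restriction on multiplicities. When the condition fails we determine the Gevrey classes in which the problem is well posed. The proof describes the solutions by non-oscillating amplitudes and phases, uniformly in the frequency.
\end{abstract}

\maketitle

\section*{Introduction}

\noindent
The Cauchy problem for a linear evolution equation is sensitive to terms of lower order wherever characteristic roots collide. Restrictions on these terms that make the problem well posed are called {\it Levi conditions}. For constant coefficients the exact condition is classical. The next case is that of coefficients which depend only on time, and do so analytically. Here exact conditions have been found for roots of low multiplicity and for special patterns of collision, while the general case has remained open. In this paper we give a necessary and sufficient condition for {\it all\/} such equations and systems.

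We first fix the setting. Let $J=[0,T]$ with $T>0$. Let $A(t,\xi)$ be an $m\times m$ matrix of polynomials in $\xi\in\R^d$, whose complex-valued coefficients are real analytic functions of $t$ on a neighborhood of $J$. Consider the system
\begin{equation}\tag{$\ast$}\label{eq:pde}
\partial_t u\ =\ A(t,D_x)u\qquad (t\in J,\ x\in\R^d,\ D_x=-\ii\partial_x).
\end{equation}
We do not assume hyperbolicity, and the order in $x$ is arbitrary. Fourier transformation in $x$ gives a family of ordinary differential equations
\begin{equation}\tag{$\ast\ast$}\label{eq:ode}
\hat u'\ =\ A(t,\xi)\,\hat u.
\end{equation}
Let $U(t,s,\xi)$ be the matrix taking $\hat u(s,\xi)$ to $\hat u(t,\xi)$, and put
$$\Gamma(\xi)\ :=\ \max_{0\le s\le t\le T}\log\|U(t,s,\xi)\|,\qquad \jxi\ :=\ 2+|\xi|.$$
Following Petrowsky~\cite{Pe}, we call \eqref{eq:pde} {\it well posed\/} (in $H^\infty$) if for some $\nu$ the operators $u(s)\mapsto u(t)$, $0\le s\le t\le T$, are uniformly bounded from the Sobolev space $H^\nu$ to $L^2$. By Plancherel's theorem this means $\Gamma(\xi)=O(\log\jxi)$. The problem is to express this bound on the solutions in terms of the coefficients.

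Fix $\xi$ and write $\partial=d/dt$. If \eqref{eq:pde} comes from a scalar equation of order $m$ in~$t$, then \eqref{eq:ode} amounts to $Lv=0$ for an operator
$$L\ =\ a_0\partial^m+a_1\partial^{m-1}+\cdots+a_m,\qquad a_0=1.$$
A general system is brought to this form by the explicit substitution in Section~\ref{sec:ops}. For a function $c$ of $t$, define an operator $L_c$ and a polynomial $p_c$ by
$$L_c\ :=\ \sum_{j=0}^m a_j(\partial+c)^{m-j}\ =\ \sum_{j=0}^m b_j\partial^{m-j},\qquad
p_c(\tau)\ :=\ \sum_{j=0}^m b_j(\tau-c)^{m-j}.$$
Thus $p_0$ is the full symbol of $L$, and $p_c$ is the symbol recomputed after $\exp\int c$ has been factored out of the unknown. The roots of $p_0$ can be misleading. For instance, $(\partial-\ii t\xi)^2$ gives a well posed problem, but its symbol $(\tau-\ii t\xi)^2-\ii\xi$ has a root with real part $\sqrt{|\xi|/2}$.

We therefore correct the roots, $m$ times. Put $\Phi_0:=\{0\}$. Let $\Phi_{k+1}$ consist of the members of $\Phi_k$ and, for each $c\in\Phi_k$, the arithmetic means of all nonempty subfamilies of the $m$ roots of $p_c$. Then $\Phi:=\Phi_m$ is a finite family of functions, each defined and analytic at all but finitely many $t\in J$. Let $\varepsilon_c$ be the distance from $c$ to the nearest root of $p_c$, and set
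$$\gamma(t,\xi)\ :=\ \max_{c\in\Phi}\ (\Re c-2\varepsilon_c).$$
Finally, let $\mu(\xi)$ be the supremum of $0$ and the products $y\,|I|$, where $y\ge0$ and $I\subseteq J$ is an interval such that $\gamma(t,\xi)\ge y$ for all but finitely many $t\in I$.

\begin{theoremA}
The system \eqref{eq:pde} is well posed if and only if $\mu$ is bounded on $\R^d$.
\end{theoremA}

\noindent
In words, $\gamma$ may not stay above a large multiple of $1/|I|$ on any interval $I$. For a scalar equation with constant coefficients, $\gamma$ is the largest real part of a root of $p_0$, so we recover the classical condition. Theorem~A is a consequence of a two-sided estimate, which holds whether or not the problem is well posed:

\begin{theoremB}
There is a constant $C>0$ such that for all $\xi\in\R^d$,
$$C^{-1}\mu(\xi)-\log\jxi\ \le\ \Gamma(\xi)\ \le\ C\big(1+\mu(\xi)\big)\log\jxi.$$
\end{theoremB}

\noindent
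For $\sigma\ge1$ and $\varepsilon>0$, let $G^\sigma_\varepsilon$ be the space of $f$ with $\exp(\varepsilon|\xi|^{1/\sigma})\hat f\in L^2$. Call \eqref{eq:pde} {\it well posed in the Gevrey class of order $\sigma$\/} if for each $\varepsilon>0$ there is an $\varepsilon'>0$ such that the operators $u(s)\mapsto u(t)$ are uniformly bounded from $G^\sigma_\varepsilon$ to $G^\sigma_{\varepsilon'}$. Equivalently, $\Gamma(\xi)=o(|\xi|^{1/\sigma})$ as $|\xi|\to\infty$.

\begin{corOne}
Suppose \eqref{eq:pde} is not well posed. Then there is a rational $\kappa>0$ such that $\rho^{-\kappa}\sup_{|\xi|\le\rho}\mu(\xi)$ has a finite positive limit as $\rho\to\infty$, and \eqref{eq:pde} is well posed in the Gevrey class of order $\sigma$ iff $\sigma\kappa<1$. In particular, a system that is well posed in all Gevrey classes is well posed in $H^\infty$.
\end{corOne}

\noindent
The last statement is false for coefficients that are merely smooth, already for $u_{tt}=a(t)u_{xx}$ with $a\ge0$; see \cite{CJS,CS}.

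\begin{corTwo}
There is an algorithm which, given $T\in\Q$ and a system \eqref{eq:pde} with coefficients in $\Q(\ii)[t]$, decides whether it is well posed and, if not, computes $\kappa$.
\end{corTwo}

\begin{example}
For $m=2$ one may replace $\gamma$ by
$$\gamma_2\ :=\ |\Re\sqrt q|-\tfrac12\Re a_1,\qquad q\ :=\ \tfrac14a_1^2+\tfrac12a_1'-a_2;$$
see the end of Section~\ref{sec:growth}. For $u_{tt}=t^{2k}u_{xx}+t^lu_x$ the function $t\gamma_2$ is comparable to $\min(t^{l+1-k},\,t^{1+l/2}|\xi|^{1/2})$. Hence this equation is well posed iff $l\ge k-1$, and otherwise $\kappa=(k-l-1)/(2k-l)$. This agrees with Ivrii~\cite{Iv}.
\end{example}

\noindent
Our method comes from a recent paper of Aschenbrenner, van den Dries, and van der Hoeven~\cite{ADH}. They show that the oscillating solutions of a second-order equation over a Hardy field have an amplitude and a phase in a larger Hardy field. These are obtained from the Riccati equation, solved over a complexified Hardy field, and they turn questions about oscillating solutions into comparisons of non-oscillating functions.

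We carry out this idea in every order and uniformly in the parameter $\xi$ (Theorem~\ref{thm:normal}). The extension theorems behind \cite{ADH} are not needed here. An error of the size of a logarithmic derivative is harmless for us, and to that precision the Riccati equation has solutions in the finite family $\Phi$. We prove this in the Hardy field of a curve along which uniformity is supposed to fail.

\subsection*{Earlier work}
The case of constant coefficients is due to Petrowsky~\cite{Pe} and G{\aa}rding~\cite{Ga}. Ivrii and Petkov~\cite{IP} found general necessary conditions. For analytic coefficients depending on time, Colombini, Jannelli, and Spagnolo~\cite{CJS} proved well-posedness of weakly hyperbolic second-order equations without lower order terms.

Conditions that are both necessary and sufficient were obtained by Nishitani for second-order equations~\cite{Ni1} and $2\times2$ systems~\cite{Ni2} in one space variable. There the coefficients may also depend on $x$, a case that we do not treat. Colombini and Orr\`u~\cite{CO} found such a condition for a class of homogeneous equations, and Yagdjian~\cite{Ya} for operators whose roots coalesce at a common rate.

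Closest to Theorem~A is the work of Wakabayashi~\cite{Wa1,Wa2} on time-dependent coefficients in several space variables. It concerns second-order operators and double characteristics, and he has since taken up triple characteristics. For arbitrary multiplicities there are various sufficient conditions, such as those in \cite{GR,JT}. To our knowledge no exact condition was known for general operators with characteristics of multiplicity four or more, even in one space variable.

Several further ingredients are borrowed. Weights of the form $1/|t-t_j(\xi)|$ appear in the works just cited. Energies built from products of all but one factor are classical~\cite{Py}, and separating multiple roots artificially is the idea behind quasi-symmetrizers~\cite{DS}. Iwano and Sibuya~\cite{IS} treat turning points by cutting the domain into zones. Our use of Gauss norms is modeled on \cite[Chapter~6]{Ke}, and recentering at a mean is the Tschirnhaus step of the Newton--Puiseux algorithm. The quotient estimated in condition~(2) of Section~\ref{sec:roots} is a differential version of the Weierstrass correction~\cite{Sm}.

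\subsection*{Organization of the paper}
Sections~\ref{sec:ops} and~\ref{sec:suban} contain preliminaries on differential operators and on subanalytic families. The main step is in Section~\ref{sec:roots}, where we select approximate solutions of the Riccati equation from $\Phi$. In Section~\ref{sec:normal} we use them to diagonalize \eqref{eq:ode} up to a small error. Theorems~A and~B and the corollaries are proved in Section~\ref{sec:growth}.

\subsection*{Notations and conventions}
Primes and $\partial$ denote derivatives with respect to~$t$, except that $c'$ and $\varepsilon'$ are just names. Roots are counted with multiplicity, and $\|\cdot\|$ is the Euclidean operator norm. For $S\subseteq J\times\R^d$ we put $S_\xi:=\{t:(t,\xi)\in S\}$. The letter $C$ stands for positive constants, independent of $t$ and $\xi$, that may change from line to line. We fix $r\ge1$ with $\|A(t,\xi)\|\le C\jxi^r$.

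\section{Linear Differential Operators}\label{sec:ops}

\noindent
In this section we estimate products of first-order operators and reduce \eqref{eq:ode} to a scalar equation.

\subsection*{Riccati transforms}
For a smooth function $h$ put $R_n(h):=(\partial+h)^n(1)$. Conjugating $\partial^n$ by $\exp\int h$ and using Leibniz's rule gives
\begin{equation}\label{eq:leibniz}
(\partial+h)^n\ =\ \sum_{k=0}^n\binom nk R_{n-k}(h)\,\partial^k.
\end{equation}
The {\it Riccati transform\/} of an operator $P=\sum_k f_k\partial^k$, evaluated at $h$, is
$$P[h]\ :=\ \sum_k f_kR_k(h)\ =\ e^{-\int h}P\big(e^{\int h}\big).$$
It is linear in the coefficients $f_k$ and does not involve their derivatives.

\begin{lemma}\label{lem:product}
Let $1\le n\le m$ and $\phi,C_0>0$. Suppose that at some point the smooth functions $h_1,\dots,h_n$ satisfy $|h_j^{(k)}|\le C_0\phi^k|h_j|$ for $k\le m$. Then at this point
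$$\big|(\partial+h_1)\cdots(\partial+h_n)(1)-h_1\cdots h_n\big|\ \le\ C\sum_{S\subsetneq\{1,\dots,n\}}\phi^{\,n-|S|}\prod_{j\in S}|h_j|,$$
where $C$ depends only on $m$ and $C_0$.
\end{lemma}
\begin{proof}
Each factor either multiplies by $h_j$ or differentiates. So the difference on the left is a sum of boundedly many monomials $\prod_{j\in S}h_j^{(k_j)}$, where $S$ is a proper subset and $\sum k_j=n-|S|$.
\end{proof}

\noindent
If all $h_j$ equal $h$, then we obtain
\begin{equation}\label{eq:Rn}
|R_n(h)-h^n|\ \le\ C\phi\,(\phi+|h|)^{n-1}.
\end{equation}

\subsection*{A cyclic vector}
The following construction is standard; cf.~\cite{Ka}. For a row vector $e(t,\xi)$ put $e_0:=e$ and $e_{k+1}:=e_k'+e_kA$. Let $E$ be the matrix with rows $e_0,\dots,e_{m-1}$. Now $e_k-e^{(k)}$ is a linear expression in $e,\dots,e^{(k-1)}$ whose coefficients are polynomial in $\xi$. Hence there is a unique $e$, polynomial in $t$ of degree $<m$, for which $E(0,\xi)$ is the identity matrix, and this $e$ is polynomial in $\xi$. We fix it and put $W:=\det E$.

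Since $W(0,\xi)=1$, each $W(\cdot,\xi)$ has only finitely many zeros in $J$. Away from them we define the coefficients of $L$ by
$$(a_m,\dots,a_1)\ :=\ -e_mE^{-1}.$$
If $\hat u$ solves \eqref{eq:ode}, then $v:=e\hat u$ satisfies $v^{(k)}=e_k\hat u$. Therefore
\begin{equation}\label{eq:cyclic}
(v,v',\dots,v^{(m-1)})^{\mathrm t}\ =\ E\hat u,\qquad Lv\ =\ 0.
\end{equation}
If $A$ is the companion matrix of a scalar equation, then $E$ is the identity and $L$ is the operator of that equation.

\section{Subanalytic Families}\label{sec:suban}

\noindent
From now on {\it definable\/} means globally subanalytic, that is, definable in the o-minimal structure $\R_{\mathrm{an}}$. We identify $\C$ with $\R^2$. Definable sets are closed under first-order constructions, and $A$ is definable on $J\times\R^d$. We use the following facts; see \cite{DM} for (D1)--(D3) and \cite{LR,DSp} for (D4).
\begin{enumerate}
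\item[(D1)] If $S\subseteq J\times\R^d$ is definable, then $S_\xi$ is a union of points and intervals, whose number is bounded independently of $\xi$.
\item[(D2)] If $f$ is a definable function on $J\times\R^d$, then there is a definable set $Z$ with finite fibers such that $f(\cdot,\xi)$ is analytic on each component of $J\setminus Z_\xi$, and also monotone there if $f$ is real.
\item[(D3)] A definable family of nonempty sets has a definable choice function. The germs at $+\infty$ of definable real functions of one variable $x$ form a real closed Hardy field $\mathcal H$. Each nonzero element of $\mathcal H$ is asymptotic to $ax^q$ for some $a\in\R\setminus\{0\}$ and $q\in\Q$.
\item[(D4)] If $g\colon J\times\R^d\to\R$ is definable, then $J\times\R^d$ is covered by finitely many definable sets on each of which $g(t,\xi)=a(\xi)\,|t-\theta(\xi)|^q\,w(t,\xi)$. Here $a$, $\theta$, $w$ are definable, $q\in\Q$, $t\ne\theta(\xi)$, and $1/2\le w\le2$.
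\end{enumerate}
By (D3), a nonnegative definable function that is $O(\log x)$ as $x\to+\infty$ is $O(1)$.

\subsection*{The local scale}
Given a definable $Z\subseteq J\times\R^d$ with finite fibers containing $0$ and $T$, let $\delta(t,\xi)$ be the distance from $t$ to $Z_\xi$. Outside $Z$ put $\phi:=1/\delta$.

\begin{lemma}\label{lem:scale}
For each definable $f\colon J\times\R^d\to\C$ there are such a set $Z$ and a constant $C$ with $|f^{(k)}|\le C\phi^k|f|$ outside $Z$, for $k\le m$. This remains true when $Z$ is enlarged.
\end{lemma}
\begin{proof}
The last claim is clear. By considering the real and imaginary parts of $f,\dots,f^{(m-1)}$, it suffices to obtain $|g'|\le C\phi|g|$ for a real definable $g$.

Apply (D4) to $g$. Put into $Z_\xi$ the points $0$, $T$, the boundary points of the fibers of the covering sets, and those $\theta(\xi)$ that lie in $J$. By (D2) we may also arrange that $g$ is analytic, and $g$, $g'$ are monotone, between consecutive points of $Z_\xi$.

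Let $t\notin Z_\xi$ and $|s-t|\le\delta/2$. Then $s$ lies in every covering set that contains $t$, and $|t-\theta(\xi)|\ge\delta$. Hence $|g(s,\xi)|\le C|g(t,\xi)|$. As $g'$ is monotone and does not change sign, one of the two points $s=t\pm\delta/2$ satisfies
$$\tfrac12\delta\,|g'(t,\xi)|\ \le\ |g(s,\xi)-g(t,\xi)|\ \le\ (C+1)\,|g(t,\xi)|.\qedhere$$
\end{proof}

\noindent
Number the roots of each $p_c$ in the lexicographic order of their real and imaginary parts. By induction and (D2), $\Phi$ is then a finite indexed family of definable functions on $J\times\R^d$. Here we give a function the value $0$ where it is undefined, which for each $\xi$ concerns only finitely many $t$. Thus $\gamma$ is definable, and so is $\mu\colon\R^d\to[0,+\infty]$.

{\it In the rest of the paper we fix $Z$ with the following properties.} Between consecutive points of $Z_\xi$, the function $W$ has no zero, the members of $\Phi$ are defined and analytic, and $\gamma$ and $|W|$ are monotone. Moreover, for some constant $C_0\ge m!$,
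\begin{equation}\label{eq:tame}
\big|\partial^k(c-c')\big|\ \le\ C_0\,\phi^k\,|c-c'|\qquad(c,c'\in\Phi,\ k\le m)
\end{equation}
outside $Z$. Such a set exists by (D2) and Lemma~\ref{lem:scale}. We put $X:=\jxi+\phi$. Since $X\ge2$, constant factors can be absorbed into powers of $X$.

\begin{lemma}\label{lem:bounds}
Outside $Z$ we have $\gamma\le\mu\phi$. Moreover $\|E\|$, $\|E^{-1}\|$, and all $|c^{(k)}|$ with $c\in\Phi$, $k\le m$ are at most $X^C$.
\end{lemma}
\begin{proof}
Let $t\notin Z_\xi$. By monotonicity, $\gamma(\cdot,\xi)\ge\gamma(t,\xi)$ on one of the intervals $(t-\delta,t)$, $(t,t+\delta)$. This gives $\delta\gamma\le\mu$.

The functions $W(\cdot,\xi)$ lie in a fixed finite-dimensional space $V$ of analytic functions on $J$. For $0<x\le T$, let $g(x)$ be the infimum of $\max_I|w|$ over the closed intervals $I\subseteq J$ of length $x$ and the $w\in V$ with $\max_J|w|=1$. Then $g$ is definable and increasing, and it is positive by compactness and analyticity. So $g(x)\ge x^C/C$ by (D3). Now $\max_J|W(\cdot,\xi)|\ge1$, and $|W(t,\xi)|$ is the maximum of $|W(\cdot,\xi)|$ on one of $[t-\delta,t]$, $[t,t+\delta]$. Hence $|W|\ge X^{-C}$. This bounds $\|E^{-1}\|$ and the $|a_j|$ by $X^C$, and the bound for $\|E\|$ is clear.

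Suppose $c\in\Phi$ satisfies $|c|\le X^C$. By \eqref{eq:tame} with $c'=0$, its derivatives of order $\le m$ satisfy a bound of this form. Then so do the coefficients of $p_c$, and hence its roots. Induction on $k$ now covers all $c\in\Phi_k$.
\end{proof}

\noindent
Let $\Omega$ be the set of $(t,\xi)\in J\times\R^d$ such that $t$ is neither in $Z_\xi$ nor the midpoint of two consecutive points of $Z_\xi$. On $\Omega$ the function $\phi$ is analytic in $t$, with
\begin{equation}\label{eq:phi}
|\phi^{(k)}|\ =\ k!\,\phi^{k+1},\qquad \phi\ \ge\ 2/T.
\end{equation}

\section{Characteristic Roots over a Hardy Field}\label{sec:roots}

\noindent
Let $N\ge1$ be real and put $\psi:=N\phi$. To a tuple $(c_1,\dots,c_m)\in\Phi^m$ we associate
$$\lambda_j\ :=\ c_j+j\psi,\qquad \Delta_j\ :=\ \prod_{i\ne j}(\lambda_j-\lambda_i).$$
The tuple is said to be {\bf $N$-adapted} at a point of $\Omega$ if at that point:
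\begin{enumerate}
\item $|\lambda_i-\lambda_j|\ge\max\big(\psi,\,\tfrac12|c_i-c_j|\big)$ for $i\ne j$;
\item $|L[\lambda_j]/\Delta_j|\le N\psi$ for all $j$;
\item $|\gamma-\max_j\Re c_j|\le N\psi$.
\end{enumerate}
Condition (2) says that $\lambda_j$ is an approximate solution of the Riccati equation $L[\lambda]=0$. This section is devoted to proving:

\begin{prop}\label{prop:adapted}
For all sufficiently large $N$ there is an $N$-adapted tuple at every point of $\Omega$.
\end{prop}

\subsection*{Restriction to a curve}
Suppose the proposition is false. The set of $N$ for which its conclusion fails is definable and unbounded, so it contains a half-line. By (D3) there is a definable curve $N\mapsto(t(N),\xi(N))\in\Omega$ such that, for all large $N$, no tuple is $N$-adapted at $(t(N),\xi(N))$.

{\it In the rest of this section each definable function of $(N,t,\xi)$ stands for the germ at $N=+\infty$ of its restriction to this curve.} Derivatives with respect to $t$ are taken before restricting. These germs lie in the algebraically closed field $K:=\mathcal H[\ii]$, so the $p_c$ are monic polynomials in $K[\tau]$.

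For $f,g\in K$ we write $f\preceq g$ if $f=O(g)$, and $f\prec g$ if $g\ne0$ and $f=o(g)$. Also, $f\asymp g$ means $f\preceq g\preceq f$, and $f\sim g$ means $f-g\prec g$. The bounded germs form a valuation ring $\mathcal O$ of $K$ with maximal ideal $\mathfrak o=\{f:f\prec1\}$ and residue field~$\C$. Note that $\phi\prec\psi$.

For $a\in K$ and $0<\rho\in\mathcal H$ we have the {\it closed ball\/} $\{\tau:\tau-a\preceq\rho\}$ and the {\it open ball\/} $\{\tau:\tau-a\prec\rho\}$ of radius $\rho$ around $a$. A closed ball is a disjoint union of open balls of the same radius. A ball of either kind contains the mean of any finitely many of its points.

If $B$ is the closed ball above, then the {\it Gauss norm\/} of $p=\sum_kf_k(\tau-a)^k$ is $\|p\|_B:=\max_k|f_k|\rho^k$. Up to $\asymp$ it depends only on $B$ and is multiplicative. Hence for monic $p$ with roots $\tau_j$,
\begin{equation}\label{eq:gauss}
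\|p\|_B\ \asymp\ \prod_j\max\big(\rho,|\tau_j-a|\big).
\end{equation}

\subsection*{Comparing symbols}
The polynomials $p_c$ differ from each other, but they agree well on any ball that contains their centers:

\begin{lemma}\label{lem:rouche}
Let $B$ be a closed ball of radius $\rho\succeq\psi$, let $c,c'\in\Phi$ lie in $B$, and let $B'\subseteq B$ be an open ball of radius $\rho$. Then $p_c$ and $p_{c'}$ have the same number of roots in $B'$, and the sums of these roots differ by $O(\phi)$.
\end{lemma}
\begin{proof}
Put $h:=c'-c\preceq\rho$ and write $L_c=\sum_nb_{m-n}\partial^n$. Then $L_{c'}=\sum_nb_{m-n}(\partial+h)^n$ and $p_c=\sum_nb_{m-n}(\tau-c'+h)^n$. So by \eqref{eq:leibniz},
$$p_{c'}-p_c\ =\ \sum_nb_{m-n}\sum_{k<n}\binom nk\big(R_{n-k}(h)-h^{n-k}\big)(\tau-c')^k.$$
By \eqref{eq:tame} and \eqref{eq:Rn} we have $R_{n-k}(h)-h^{n-k}\preceq\phi\rho^{n-k-1}$. Therefore
$$\|p_{c'}-p_c\|_B\ \preceq\ \eta\,\|p_c\|_B,\qquad\text{where }\eta:=\phi/\rho\prec1.$$

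Make an affine change of variable that takes $B$ to $\mathcal O$ and $B'$ to $\mathfrak o$, and divide both polynomials by $\|p_c\|_B$. This yields $p,\tilde p\in\mathcal O[\tau]$ of Gauss norm $\asymp1$ with $p-\tilde p\in\eta\mathcal O[\tau]$. Write $p=p_1p_2$ and $\tilde p=\tilde p_1\tilde p_2$, where $p_1$, $\tilde p_1$ are monic and account for exactly the roots in $\mathfrak o$. Then all four factors lie in $\mathcal O[\tau]$, and $p_2(0)$, $\tilde p_2(0)$ are units by \eqref{eq:gauss}. Reduction modulo $\mathfrak o$ shows that $p_1$ and $\tilde p_1$ have the same degree $k$.

Suppose $k\ge1$. The ring $(\mathcal O/\eta\mathcal O)[\tau]/(p_1)$ is free over $\mathcal O/\eta\mathcal O$ with basis $1,\dots,\tau^{k-1}$, and it is local with maximal ideal generated by $\mathfrak o$ and $\tau$. In this ring $\tilde p_2$ is a unit and $\tilde p_1\tilde p_2=0$, so $\tilde p_1=0$. Hence $\tilde p_1-p_1\in\eta\mathcal O[\tau]$, and the sums of the roots of $p_1$ and $\tilde p_1$ differ by $O(\eta)$. In the original variable they differ by $O(\eta\rho)=O(\phi)$.
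\end{proof}

\noindent
In particular, $p_c$ and $p_{c'}$ have the same number of roots in $B$.

\subsection*{Separating clusters}
Let $c'\in\Phi$. We say that $\tau\in K$ {\it matches $c\in\Phi$ as seen from $c'$\/} if
$$\text{either}\quad \tau-c'\preceq\psi\ \text{ and }\ c-c'\preceq\psi,\qquad\text{or}\quad \tau-c'\sim c-c'\succ\psi.$$
The next lemma explains why $m$ rounds of corrections suffice.

\begin{lemma}\label{lem:clusters}
Let $B$ be $K$ or an open ball of radius $\succ\psi$, and let $c\in\Phi_n$ lie in $B$. Suppose $p_c$ has exactly $k\ge1$ roots in $B$, their mean is $c+O(\phi)$, and $n+k\le m+1$. Then there are $c_1,\dots,c_k\in\Phi$ in $B$ such that:
\begin{enumerate}
\item[\textup{(i)}] for all $i$, $j$, either $c_i=c_j$ or $c_i-c_j\succ\psi$;
\item[\textup{(ii)}] for each $c'\in\Phi$ in $B$, the polynomial $p_{c'}$ has exactly $k$ roots in $B$, and these can be numbered $\tau_1,\dots,\tau_k$ so that $\tau_j$ matches $c_j$ as seen from $c'$.
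\end{enumerate}
\end{lemma}
\begin{proof}
The count of roots in (ii) is trivial if $B=K$. Otherwise it follows from Lemma~\ref{lem:rouche}, applied to the closed ball of the same radius that contains $B$. For the rest we use induction on $k$.

Let $\rho$ be the maximum of $\psi$ and the distances from $c$ to the roots of $p_c$ in $B$. Let $B_0\subseteq B$ be the closed ball of radius $\rho$ around $c$. We shall choose all $c_j$ in $B_0$.

With any such choice, (ii) holds for $c'\notin B_0$. Indeed, put $\rho':=|c'-c|\succ\rho$. The open ball of radius $\rho'$ around $c$ lies in $B$ and contains $k$ roots of $p_c$. By Lemma~\ref{lem:rouche} it contains $k$ roots of $p_{c'}$. Each of them satisfies $\tau-c'\sim c-c'\sim c_j-c'\succ\psi$ for all~$j$. So we only need to consider $c'\in B_0$.

{\it Case $\rho\asymp\psi$.} This includes the case $k=1$. Take $c_1=\cdots=c_k=c$. For $c'\in B_0$ the polynomial $p_{c'}$ has $k$ roots in $B_0$ by Lemma~\ref{lem:rouche}, and each of them matches $c$ as seen from $c'$.

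{\it Case $\rho\succ\psi$.} Let $B_1,\dots,B_s$ be the open balls of radius $\rho$ in $B_0$ that contain roots of $p_c$, and let $k_i$ be the number of roots in $B_i$. Some root has distance $\rho$ from $c$. If $s=1$, then the mean of the $k$ roots would also have distance $\asymp\rho$ from $c$, contrary to hypothesis. Thus $s\ge2$, and $k_i<k$ for all $i$.

Let $c^{[i]}\in B_i$ be the mean of the roots of $p_c$ in $B_i$. Then $c^{[i]}\in\Phi_{n+1}$ and $n+1+k_i\le m+1$. By Lemma~\ref{lem:rouche} for $B_0$, the polynomial $p_{c^{[i]}}$ has exactly $k_i$ roots in $B_i$, and their mean is $c^{[i]}+O(\phi)$. So the inductive hypothesis gives a list of $k_i$ elements of $\Phi$ in $B_i$. Let $c_1,\dots,c_k$ be the concatenation of these lists. Points of different $B_i$ have distance $\asymp\rho\succ\psi$, so (i) holds.

Let $c'\in\Phi$ lie in $B_0$. By Lemma~\ref{lem:rouche}, $p_{c'}$ has $k_i$ roots in $B_i$ for each $i$. If $c'\in B_i$, then we number these roots using the inductive hypothesis. If $c'\notin B_i$, then any numbering will do, since $\tau-c_j\prec\rho\asymp c_j-c'$ for $\tau,c_j\in B_i$. This proves (ii).
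\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:adapted}]
The mean of all roots of $p_0$ is $c:=-a_1/m\in\Phi_1$. The coefficient of $\partial^{m-1}$ in $L_c$ is $a_1+mc=0$, so the roots of $p_c$ have mean $c$. Thus Lemma~\ref{lem:clusters} applies with $B=K$, $n=1$, $k=m$, and gives $c_1,\dots,c_m$. We show that this tuple is $N$-adapted at $(t(N),\xi(N))$ for all large $N$, which is a contradiction.

By (i), for $i\ne j$ either $c_i=c_j$ and $\lambda_i-\lambda_j=(i-j)\psi$, or $\lambda_i-\lambda_j\sim c_i-c_j\succ\psi$. This gives (1), and also $\lambda_i-\lambda_j\asymp\max(\psi,|c_i-c_j|)$.

Fix $j$, write $L_{c_j}=\sum_nb_{m-n}\partial^n$, and let $B$ be the closed ball of radius $\psi$ around~$c_j$. By \eqref{eq:phi} and \eqref{eq:Rn} we have $R_n(j\psi)\preceq\psi^n$. Using \eqref{eq:gauss} and then (ii) with $c'=c_j$, we obtain
$$L[\lambda_j]\ =\ \sum_nb_{m-n}R_n(j\psi)\ \preceq\ \|p_{c_j}\|_B\ \asymp\ \prod_{i=1}^m\max\big(\psi,|c_i-c_j|\big)\ \asymp\ \psi\Delta_j.$$
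Since $\psi\prec N\psi$, this gives (2).

By (ii) with $c'=c_j$ we have $\varepsilon_{c_j}\preceq\psi$. So $\gamma\ge\Re c_j-O(\psi)$ for all $j$. Conversely, let $c'\in\Phi$, and let $\tau_j$ be a root of $p_{c'}$ nearest to $c'$, numbered as in (ii). Then either $c_j-c'\preceq\psi$ or $|c_j-c'|\sim\varepsilon_{c'}$. In both cases $\Re c'-2\varepsilon_{c'}\le\Re c_j+O(\psi)$. Hence $\gamma-\max_j\Re c_j\preceq\psi$, which gives (3).
\end{proof}

\section{Amplitudes and Phases}\label{sec:normal}

\noindent
We return to functions on $\Omega$. Given an $N$-adapted tuple, put
$$Q_l\ :=\ \prod_{i\ne l}(\partial-\lambda_i)\qquad(l=1,\dots,m),$$
with the factors in the order of their indices. The next lemma says that the $Q_l$ behave like the polynomials in Lagrange's interpolation formula.

\begin{lemma}\label{lem:lagrange}
There is a constant $C$, independent of $N$, such that at each point where the tuple is $N$-adapted we have, for all $j$ and $l$,
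$$\big|Q_l[\lambda_j]/\Delta_j-\delta_{lj}\big|\ \le\ C/N,\qquad
\big|\big((\partial-\lambda_l)Q_l\big)[\lambda_j]/\Delta_j\big|\ \le\ C\phi.$$
Here $\delta_{lj}$ is the Kronecker symbol.
\end{lemma}
\begin{proof}
Fix $j$ and put $h_i:=\lambda_j-\lambda_i$. Then $h_j$ vanishes identically, $|h_i|\ge N\phi$ for $i\ne j$, and $\Delta_j=\prod_{i\ne j}h_i$. By \eqref{eq:tame}, \eqref{eq:phi}, and (1),
$$|h_i^{(k)}|\ \le\ C_0\phi^k\big(|c_i-c_j|+m\psi\big)\ \le\ (m+2)\,C_0\,\phi^k|h_i|\qquad(i\ne j,\ k\le m).$$
The Riccati transform at $\lambda_j$ of a product of factors $\partial-\lambda_i$ is the corresponding product of the factors $\partial+h_i$, applied to $1$. So Lemma~\ref{lem:product} applies, and the terms with $j\in S$ vanish.

For $Q_j$ the main term is $\Delta_j$, and each error term is at most $C|\Delta_j|/N$. For $Q_l$ with $l\ne j$ the main term is $0$, and each error term is at most $C\phi|\Delta_j|/|h_l|\le C|\Delta_j|/N$. For the product of all $m$ factors the main term is $0$, and each error term is at most $C\phi|\Delta_j|$.
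\end{proof}

\noindent
We now obtain the uniform description of the solutions announced in the introduction. In it, $\exp\int\Re\lambda_j$ are the amplitudes and $\int\operatorname{Im}\lambda_j$ the phases.

\begin{theorem}\label{thm:normal}
There are a constant $C_1$ and a partition of $\Omega$ into finitely many definable sets $S$ with the following property. On each $S$ there are definable functions $\lambda_1,\dots,\lambda_m$ and a definable invertible matrix function $G$ such that, on every open interval in a fiber $S_\xi$, these are analytic in $t$ and the substitution $z=G\hat u$ turns \eqref{eq:ode} into
$$z'\ =\ \big(\operatorname{diag}(\lambda_1,\dots,\lambda_m)+F\big)z,$$
where
$$\|F\|\ \le\ C_1\phi,\qquad \big|\gamma-\max_j\Re\lambda_j\big|\ \le\ C_1\phi,\qquad \|G\|,\ \|G^{-1}\|\ \le\ X^{C_1}.$$
\end{theorem}
\begin{proof}
Fix $N$ so large that Proposition~\ref{prop:adapted} applies and the matrix $(Q_l[\lambda_j]/\Delta_j)$ in Lemma~\ref{lem:lagrange} is within $1/2$ of the identity. From now on constants may depend on $N$. Partition $\Omega$ into definable sets, on each of which one fixed tuple is $N$-adapted, and work on one of these sets. The estimate for $\gamma$ follows from (3).

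Since the matrix $(Q_l[\lambda_j])$ is invertible, the coefficient vectors of $Q_1,\dots,Q_m$ are linearly independent at each point. So every operator $P$ of order $<m$ can be written uniquely as $P=\sum_lf_lQ_l$. Taking Riccati transforms at the $\lambda_j$ gives
\begin{equation}\label{eq:interp}
\max_l|f_l|\ \le\ C\max_j\big|P[\lambda_j]/\Delta_j\big|.
\end{equation}
The operator $(\partial-\lambda_i)Q_i-L$ has order $<m$. By \eqref{eq:interp}, Lemma~\ref{lem:lagrange}, and (2),
$$(\partial-\lambda_i)Q_i\ =\ L+\sum_lF_{il}Q_l\qquad\text{with }|F_{il}|\le C\phi.$$

Let $\hat u$ solve \eqref{eq:ode}, let $v=e\hat u$, and put $z_i:=Q_iv$. Since $Lv=0$, we get $z_i'=\lambda_iz_i+\sum_lF_{il}z_l$. By \eqref{eq:cyclic} we have $z=G\hat u$ with $G:=YE$, where the rows of $Y$ are the coefficient vectors of the $Q_i$.

By Lemma~\ref{lem:bounds} and \eqref{eq:phi}, the $\lambda_j$ and their derivatives of order $\le m$ are bounded by $X^C$. Hence $\|Y\|\le X^C$. Also $|\Delta_j|\ge(2/T)^{m-1}$, so \eqref{eq:interp} for $P=1,\partial,\dots,\partial^{m-1}$ gives $\|Y^{-1}\|\le X^C$. Together with Lemma~\ref{lem:bounds} this bounds $G$ and $G^{-1}$.
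\end{proof}

\section{Growth of Solutions}\label{sec:growth}

\noindent
In this section we prove the results stated in the introduction. We use the partition and the constant $C_1$ from Theorem~\ref{thm:normal}. By (D1), there is for each $\xi$ a set of at most $C$ points of $J$, containing $Z_\xi$, such that each complementary open interval lies in a fiber of one set $S$ of the partition. We may arrange that on each of these intervals the inequalities
\begin{equation}\label{eq:order}
\Re\lambda_i\ \ge\ \Re\lambda_j,\qquad \Re\lambda_i-\Re\lambda_j\ \ge\ 2C_1\phi\qquad(1\le i,j\le m)
\end{equation}
have constant truth values. We call these intervals the {\it zones\/} for $\xi$.

\subsection*{The upper bound}

\begin{lemma}\label{lem:upper}
We have $\Gamma(\xi)\le C\big(1+\mu(\xi)\big)\log\jxi$ for all $\xi$.
\end{lemma}
\begin{proof}
Put $\eta:=\jxi^{-r}$ and let $0\le s\le t\le T$. Cut $[s,t]$ into at most $C$ intervals such that the interior of each lies either in $\{\delta\le\eta\}$, or in a zone and in $\{\delta\ge\eta\}$.

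The intervals of the first kind have total length at most $C\eta$. Since $\|A\|\le C/\eta$, they contribute at most $C$ to $\log\|U(t,s,\xi)\|$.

On an interval of the second kind we have $X^{C_1}\le\jxi^C$. By Theorem~\ref{thm:normal} and Lemma~\ref{lem:bounds},
$$(|z|^2)'\ \le\ 2(\gamma+2C_1\phi)\,|z|^2\ \le\ 2(\mu+2C_1)\,\phi\,|z|^2.$$
The integral of $\phi$ over $\{\delta\ge\eta\}$ is at most $C\log\jxi$, because the cardinality of $Z_\xi$ is bounded. So each such interval contributes at most $C(1+\mu)\log\jxi$, including the cost of passing from $\hat u$ to $z$ and back.
\end{proof}

\subsection*{The lower bound}
Call $(\xi,I,y)$ {\it admissible\/} if $I\subseteq J$ is an interval of positive length, $y\ge0$, and $\gamma(t,\xi)\ge y$ for all but finitely many $t\in I$.

\begin{lemma}\label{lem:cone}
If $(\xi,I,y)$ is admissible, then there are $s<t$ in $I$ with
$$y\,|I|\ \le\ C\max\big(0,\log\|U(t,s,\xi)\|\big)+C\log\big(\jxi+1/|I|\big).$$
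\end{lemma}
\begin{proof}
Take a zone whose intersection with $I$ is as long as possible, and let $[s,t]$ be the middle third of this intersection. Then $t-s\ge|I|/C$, and $\phi\le1/(t-s)$ on $[s,t]$.

By \eqref{eq:order} we can renumber so that $\Re\lambda_1\ge\cdots\ge\Re\lambda_m$ on $[s,t]$. Let $k$ be the least index for which $\Re\lambda_k-\Re\lambda_{k+1}\ge2C_1\phi$ on $[s,t]$, and $k:=m$ if there is none. The earlier gaps are less than $2C_1\phi$ throughout $[s,t]$, so
$$\Re\lambda_k-C_1\phi\ \ge\ \gamma-2mC_1\phi.$$
Write $z=(z_+,z_-)$, where $z_+$ consists of the first $k$ components, and put $\Theta:=|z_+|^2-|z_-|^2$. Then
\begin{align*}
\Theta'\ &\ge\ 2(\Re\lambda_k-C_1\phi)\,|z_+|^2-2(\Re\lambda_{k+1}+C_1\phi)\,|z_-|^2\\
&\ge\ 2(\Re\lambda_k-C_1\phi)\,\Theta,
\end{align*}
where the term with $z_-$ is absent if $k=m$. For the solution with $z(s)=(1,0,\dots,0)$ we obtain
$$|z(t)|^2\ \ge\ \Theta(t)\ \ge\ \exp\big(2y(t-s)-4mC_1\big).$$
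At $s$ and $t$ the norms of $G$ and $G^{-1}$ are at most $(\jxi+C/|I|)^{C_1}$. Returning to $\hat u=G^{-1}z$ gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{B}]
The upper bound is Lemma~\ref{lem:upper}. For the lower bound, let $(\xi,I,y)$ be admissible. If $|I|\ge\jxi^{-r}$, then Lemma~\ref{lem:cone} gives $y|I|\le C\big(\Gamma(\xi)+\log\jxi\big)$.

If $|I|<\jxi^{-r}$, then $\log\|U(t,s,\xi)\|\le C$ for $s<t$ in $I$, so Lemma~\ref{lem:cone} gives $y|I|\le C\log(\jxi+1/|I|)$. Let $g(x)$ be the supremum of $0$ and the numbers $y|I|$, taken over the admissible triples with $|I|<\jxi^{-r}$ and $\jxi+1/|I|\le x$. Then $g$ is definable, increasing, and $O(\log x)$, hence bounded. So $y|I|\le C$ in this case.

Combining the two cases yields $\mu(\xi)\le C\big(\Gamma(\xi)+\log\jxi\big)$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{A} and Corollary~\textup{1}]
Put
$$\mu^*(\rho)\ :=\ \sup_{|\xi|\le\rho}\mu(\xi),\qquad \Gamma^*(\rho)\ :=\ \max_{|\xi|\le\rho}\Gamma(\xi).$$
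By Theorem~B, $\mu^*$ is finite. It is also definable and increasing. If it is bounded, then \eqref{eq:pde} is well posed by Theorem~B.

Otherwise (D3) gives a rational $\kappa>0$ such that $\rho^{-\kappa}\mu^*(\rho)$ has a finite positive limit. By Theorem~B, for large $\rho$,
$$C^{-1}\rho^\kappa\ \le\ \Gamma^*(\rho)\ \le\ C\rho^\kappa\log\rho.$$
So \eqref{eq:pde} is not well posed. Moreover, $\Gamma^*(\rho)=o(\rho^{1/\sigma})$ iff $\kappa<1/\sigma$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{2}]
From the input we can write down formulas in the language of ordered fields that define $E$, $L$, $\Phi$, $\gamma$, $\mu$, and $\mu^*$. Indeed, derivatives, ordered roots, and suprema are first-order definable, and ``for all but finitely many $t\in I$'' can be replaced by ``on a dense subset of $I$''. Tarski's decision procedure then tells us whether $\mu$ is bounded. If it is not, we run through the positive rationals $\kappa$ until $\rho^{-\kappa}\mu^*(\rho)$ has a finite positive limit.
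\end{proof}

\subsection*{Equations of order two}
It remains to justify the example in the introduction. Let $m=2$ and $c=-a_1/2$. Then $L_c=\partial^2-q$, so $p_c$ has the roots $c\pm\sqrt q$. Along a curve as in Section~\ref{sec:roots}, the proof of Lemma~\ref{lem:clusters} produces the tuple $(c,c)$ if $\sqrt q\preceq\psi$, and the tuple $(c+\sqrt q,\,c-\sqrt q)$ otherwise. In both cases $\gamma_2-\max_j\Re c_j\preceq\psi$.

Thus Proposition~\ref{prop:adapted} remains true if we add the requirement $|\gamma-\gamma_2|\le N\psi$, and so $|\gamma-\gamma_2|\le C\phi$ on $\Omega$. Every interval $I\subseteq J$ has a subinterval of length at least $|I|/C$ on which $\phi\le C/|I|$. Hence replacing $\gamma$ by $\gamma_2$ changes $1+\mu$ by at most a bounded factor.

\end{document}
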